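\documentclass[a4paper, 11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mydef}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{eg}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tG}{\widetilde{G}}

\title{Pl\"unnecke inequalities for tensor products and growth in finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We adapt the weighted cutset proof of Pl\"unnecke's inequality \cite{PetridisGraph, BF} to graded modules. This gives Pl\"unnecke inequalities for the Plancherel measure of tensor products of representations of any compact group. We deduce that tensor products have power growth in all finite simple groups, including the alternating groups and the groups of bounded rank, two cases left open by Larsen, Shalev and Tiep \cite{LST}. We also answer their question on tensor cubes. As a result, every character $\chi$ of a finite simple group of Lie type either has a cube containing all irreducible characters, or satisfies $|\chi^2| \geq |\chi|^{1+\epsilon}$ with an absolute $\epsilon>0$.
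\end{abstract}

\section{Introduction}

\subsection{Background and summary of results}

Let $G$ be a finite or compact group. By a \textit{character} we mean the character of a non-zero finite dimensional complex representation, continuous but not necessarily irreducible. Write $\Irr(\chi)$ for the set of irreducible constituents of $\chi$. The \textit{Plancherel measure} of $\chi$ is
$$|\chi| = \sum_{\theta \in \Irr(\chi)} \theta(1)^2.$$
If $G$ is abelian then $\Irr(\chi)$ is a subset of the dual group, $|\chi|$ is its cardinality, and multiplying characters amounts to forming sumsets. For finite $G$ we have $|\chi| \leq |G|$, with equality exactly when $\Irr(\chi)=\Irr(G)$. In that case we call $\chi$ \textit{full}. Simple groups are always assumed to be non-abelian.

The Product Theorem of Breuillard, Green and Tao \cite{BGT} and of Pyber and Szab\'o \cite{PS}, which extends work of Helfgott \cite{Helfgott}, states that a generating set $A$ of a finite simple group $G$ of Lie type satisfies $A^3=G$ or $|A^3| \geq |A|^{1+\epsilon}$, where $\epsilon>0$ depends on the rank. Larsen, Shalev and Tiep looked for its counterpart in representation theory, and proved the following \cite[Theorems 1 and 2]{LST}.

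\begin{thm}[Larsen, Shalev, Tiep]\label{thm: LST} For every $\delta>0$ there exist $\epsilon>0$ and $R$ with the following property. Let $\chi$ be a character of a finite simple group $G$ of Lie type with $|\chi| \leq |G|^{1-\delta}$. If $\chi$ is irreducible, or if $G$ has rank at least $R$, then $|\chi^2| \geq |\chi|^{1+\epsilon}$.
\end{thm}

They list as open the case of reducible characters in bounded rank and the case of alternating groups. Kleshchev, Larsen and Tiep \cite{KLT} have since obtained growth results for symmetric and alternating groups, in all characteristics, from a theory of representations of low level. As far as we know, the statement for all $|\chi| \leq |G|^{1-\delta}$ has remained open. The other half of a Product Theorem concerns large characters, and is posed in \cite{LST} as a question.

\begin{question}[Larsen, Shalev, Tiep]\label{question} Let $\chi$ be a character of a finite simple group $G$ of Lie type. Must $\chi^3$ be full when $\log|\chi| / \log|G|$ is close enough to $1$?
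\end{question}

The groups $PSU_{2n+1}(q)$ show that the cube cannot be replaced by a square (see \cite{HSTZ, LST}). Sellke \cite{SellkeTQR} gave a positive answer for large $G$ under the much stronger assumption that $|\chi|/|G|$ is bounded below. It is shown in \cite[Theorems 6 and 7]{LST} that some bounded power of $\chi$ is full. For $PSL_n(q)$ and $PSU_n(q)$, with $q$ large in terms of $n$ and $|\chi| \geq |G|^{11/12}$, the sixth and the seventh power respectively are shown to suffice.

We settle both halves. Our growth theorem applies to every finite simple group, and to two factors of unrelated sizes.

\begin{thm}\label{thm: growth} There is an absolute constant $\epsilon_0>0$ such that any two characters $\alpha, \beta$ of a finite simple group $G$ satisfy
$$|\alpha\beta| \geq |\alpha| \, |\beta|^{\epsilon_0 \left(1 - \frac{\log|\alpha|}{\log|G|}\right)}.$$
In particular, if $|\chi| \leq |G|^{1-\delta}$ then $|\chi^2|$ and $|\chi\overline{\chi}|$ are at least $|\chi|^{1+\epsilon_0\delta}$.
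\end{thm}

Taking $\beta$ to be the regular character shows that the exponent is best possible up to the value of $\epsilon_0$. The next result answers Question~\ref{question}.

\begin{thm}\label{thm: cube} Let $G$ be a finite simple group of Lie type, and let $\chi_1,\chi_2,\chi_3$ be characters with $|\chi_i| \geq |G|^{1-10^{-4}}$. Then $\chi_1\chi_2\chi_3$ is full.
\end{thm}

We have not optimised the exponent, and we do not recover the value $11/12$ mentioned above. Together, the two theorems give a Product Theorem whose constant does not depend on the rank.

\begin{corol}[Product Theorem for characters]\label{corol: product} There is an absolute constant $\epsilon>0$ such that, for every character $\chi$ of a finite simple group of Lie type, either $\chi^3$ is full or $|\chi^2| \geq |\chi|^{1+\epsilon}$.
\end{corol}

For small characters of groups of Lie type, \cite[Theorem 3]{LST} gives $|\alpha\beta| \geq (|\alpha||\beta|)^{1-\epsilon}$. This carries no information when $|\beta| \leq |\alpha|^{\epsilon}$. We are able to confine the loss to the smaller factor.

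\begin{thm}\label{thm: small} There is an absolute constant $C$ such that the following holds for $0<\delta \leq 1$. If $G$ is a finite simple group of Lie type and $|\alpha|, |\beta| \leq |G|^{\delta}$, then $$|\alpha\beta| \geq |\alpha| \, |\beta|^{1-C\delta^{1/3}}.$$
\end{thm}

The growth results come from a Pl\"unnecke inequality. Petridis \cite{PetridisGraph} proved Pl\"unnecke's theorem \cite{Plunnecke} by giving weight $C^{-i}$ to the $i$-th layer of a commutative graph and moving a cutset of least weight into the outer layers. Bulinski and Fish \cite{BF} showed that this argument survives when vertices are measured rather than counted. Following Bj\"orklund and Fish \cite{BjF}, they then turned it into density estimates by means of a correspondence principle. We follow the same plan, with dimension in place of measure. Our correspondence principle replaces a character by its space of matrix coefficients.

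\begin{mydef} For characters $\alpha,\beta$ of a compact group, the \textit{magnification ratio} is
$$c(\beta,\alpha) = \min \left\{ \frac{|\alpha'\beta|}{|\alpha'|} \ \middle| \ \alpha' \text{ is a character with } \Irr(\alpha') \subset \Irr(\alpha) \right\}.$$
\end{mydef}

\begin{thm}[Pl\"unnecke inequalities for tensor products]\label{thm: Plunnecke characters} Let $\alpha, \beta$ be characters of a compact group and let $1 \leq j \leq k$. Then
$$c(\beta^k,\alpha)^{1/k} \leq c(\beta^j,\alpha)^{1/j} \qquad \text{and} \qquad |\alpha\beta^j| \geq |\beta^k|^{j/k} |\alpha|^{1-j/k}.$$
\end{thm}

To apply this we need to know when $\beta^k$ is full. For groups of Lie type the following is in \cite{LST}, and for alternating groups it is a short deduction from \cite{McKay}.

\begin{prop}\label{prop: full powers} There is an absolute constant $C_0$ such that, if $\beta$ is a character of a finite simple group $G$ with $|\beta|>1$, then $\beta^k$ is full for all $k \geq C_0 \log|G|/\log|\beta|$.
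\end{prop}

\textbf{Proof of Theorem~\ref{thm: growth} and Corollary~\ref{corol: product}:} If $|\beta|=1$ then $\beta$ is a multiple of the trivial character and there is nothing to prove. Otherwise let $k = \lceil C_0 \log|G|/\log|\beta| \rceil$. Since $|\beta| \leq |G|$ we have $k \leq (C_0+1)\log|G|/\log|\beta|$. Theorem~\ref{thm: Plunnecke characters} and Proposition~\ref{prop: full powers} give
$$\frac{|\alpha\beta|}{|\alpha|} \geq \left( \frac{|G|}{|\alpha|} \right)^{1/k} \geq |\beta|^{\frac{1}{C_0+1}\left(1-\frac{\log|\alpha|}{\log|G|}\right)}.$$
This proves Theorem~\ref{thm: growth}. The corollary follows, with $\epsilon = 10^{-4}\epsilon_0$, by applying Theorem~\ref{thm: cube} or Theorem~\ref{thm: growth} according as $|\chi| \geq |G|^{1-10^{-4}}$ or not. $\blacksquare$

\medskip

Pl\"unnecke-type estimates were used to prove growth of normal subsets of simple groups by Gill, Pyber, Short and Szab\'o \cite{GPSS}. Linear versions of the case $j=1$, for division rings and certain algebras, are due to Lecouvey \cite{Lecouvey}. We have not seen such inequalities applied to tensor products.

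Theorem~\ref{thm: cube} requires a separate, spectral argument, which also works by comparing one step with $k$ steps. We bound a character at an element of small support by multiplying many random conjugates of that element. This idea is taken from Larsen and Tiep \cite{LT}. Their character bound involves a small constant, whereas three factors call for nearly square-root cancellation. We obtain this for large characters from an inequality of Scott \cite{Scott}. This argument does not apply to alternating groups, and we do not know whether Theorem~\ref{thm: cube} holds for them.

\subsection{Outline of paper}

Section~\ref{section: Definitions} introduces \textit{layered modules}, which take the place of commutative graphs. Pl\"unnecke's inequality for them is proved in Section~\ref{section: Plunnecke}, and Section~\ref{section: Correspondence} transfers it to characters. Proposition~\ref{prop: full powers} is proved in Section~\ref{section: Full powers} and Theorem~\ref{thm: small} in Section~\ref{section: Small}. Section~\ref{section: Three factors} contains the proof of Theorem~\ref{thm: cube}.

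\section{Definitions}
\label{section: Definitions}

In this section and the next, all vector spaces are complex and finite dimensional.

\begin{mydef} Let $B$ be a vector space. An \textit{$h$-layered module} over $B$ is a sequence of vector spaces $V=(V_0,\ldots,V_h)$ with bilinear maps $B \times V_i \to V_{i+1}$, written $(b,v) \mapsto bv$, such that
$$b(b'v)=b'(bv) \qquad \text{for all } b,b' \in B, \ v \in V_i \text{ and } 0 \leq i \leq h-2.$$
For a subspace $U \subset V_i$, let $BU$ be the span of the vectors $bu$ with $b \in B$ and $u \in U$. Define $B^jU$ by iteration. If $V_0 \neq 0$, the \textit{magnification ratio of order $j$} is
$$D_j = \min \left\{ \frac{\dim B^jU}{\dim U} \ \middle| \ U \text{ is a non-zero subspace of } V_0 \right\}.$$
\end{mydef}

\begin{eg}[Channels]\label{eg: channel} Let $1 \leq t \leq h-1$ and take subspaces $U_i \subset V_i$ for $i=t-1,t,t+1$. Put $U' = \{ u \in U_{t-1} \mid Bu \subset U_t \}$ and
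$$N_0 = U_{t-1}/U', \qquad N_1 = (BU_{t-1}+U_t)/U_t, \qquad N_2 = V_{t+1}/(BU_t+U_{t+1}).$$
The maps of $V$ induce the structure of a $2$-layered module on $(N_0,N_1,N_2)$, which we call the \textit{channel} at layer $t$. By construction, no non-zero element of $N_0$ is annihilated by all of $B$.
\end{eg}

We say that a group $\Gamma$ \textit{acts on} $V$ if it acts linearly on $B$ and on each $V_i$, with $\gamma(bv)=(\gamma b)(\gamma v)$. A standard submodularity argument shows that magnification ratios can be computed on invariant subspaces.

\begin{lemma}\label{lemma: invariant} If $\Gamma$ acts on $V$ then $D_j$ is attained by a $\Gamma$-invariant subspace of $V_0$.
\end{lemma}

\textbf{Proof:} For subspaces $U \subset V_0$ put $\Phi(U) = \dim B^jU - D_j \dim U \geq 0$. Since $B^j(U+W)=B^jU+B^jW$ and $B^j(U \cap W) \subset B^jU \cap B^jW$, we have
$$\Phi(U+W)+\Phi(U \cap W) \leq \Phi(U)+\Phi(W).$$
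So the subspaces on which $\Phi$ vanishes are closed under sums, and one of them contains all the others. It is non-zero, and it is invariant because $\Phi$ is. $\blacksquare$

\section{Pl\"unnecke's inequality for layered modules}
\label{section: Plunnecke}

The definition and the sequence of lemmas below are modelled on Section 3 of \cite{BF}.

\begin{mydef} A \textit{cutset} of an $h$-layered module $V$ is a sequence of subspaces $U_i \subset V_i$, for $0 \leq i \leq h$, with $U_h=0$. Its \textit{cuts} are the spaces
$$S_0 = V_0/U_0 \qquad \text{and} \qquad S_i = (BU_{i-1}+U_i)/U_i \quad (1 \leq i \leq h).$$
Given $C>0$, the \textit{weight} of the cutset is
$$w = \sum_{i=0}^h C^{-i} \dim S_i.$$
Only finitely many weights occur. A cutset of least weight is called \textit{minimal}.
\end{mydef}

One should think of $U_i$ as the part of the $i$-th layer that may still be reached, and of $S_i$ as the part removed there. The first lemma is the only place where commutativity is used. Its proof is a linear form of the argument of \cite{PetridisNew}; compare \cite{Lecouvey}.

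\begin{lemma}\label{lemma: two layers} Let $(N_0,N_1,N_2)$ be a $2$-layered module in which no non-zero element of $N_0$ is annihilated by $B$. Suppose that $\dim BT \geq C \dim T$ for every subspace $T \subset N_1$. Then $\dim N_1 \geq C \dim N_0$.
\end{lemma}

\textbf{Proof:} We may assume that $N_0 \neq 0$. Let $X \subset N_0$ attain $D_1$ and put $Y=BX$, so that $Y \neq 0$. Fix a basis $b_1,\ldots,b_r$ of $B$ and set
$$X_i = \Big\{ x \in X \ \Big| \ b_ix \in \sum_{l<i} b_lX \Big\}, \qquad Y_i = \Big\{ y \in Y \ \Big| \ b_iy \in \sum_{l<i} b_lY \Big\}.$$
Multiplication by $b_i$ maps $X/X_i$ isomorphically onto $\sum_{l \leq i} b_lX / \sum_{l<i} b_lX$, and likewise for $Y$. Hence
$$\dim Y = \sum_{i=1}^r (\dim X - \dim X_i), \qquad \dim BY = \sum_{i=1}^r (\dim Y - \dim Y_i).$$
If $x \in X_i$ and $b \in B$ then $b_i(bx) = b(b_ix) \in \sum_{l<i} b_lY$. Thus $BX_i \subset Y_i$, and so $\dim Y_i \geq D_1 \dim X_i$. As $\dim Y = D_1 \dim X$, we obtain $\dim BY \leq D_1 \dim Y$. The hypothesis applied to $T=Y$ now gives $D_1 \geq C$. Finally $\dim N_1 \geq \dim BN_0 \geq D_1 \dim N_0$. $\blacksquare$

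\medskip

We use this to empty the inner layers of a minimal cutset, one at a time.

\begin{lemma}\label{lemma: outer layers} For every $C>0$ there is a minimal cutset with $S_1=\cdots=S_{h-1}=0$.
\end{lemma}

\textbf{Proof:} Let $(U_i)$ be a minimal cutset and let $1 \leq t \leq h-1$. We show that one can make $S_t=0$ by changing only $U_{t-1}$, while keeping the cutset minimal. Such a change does not affect $S_i$ for $i>t$. The lemma then follows by taking $t=h-1,\ldots,1$ in turn.

Let $(N_0,N_1,N_2)$ and $U'$ be as in Example~\ref{eg: channel}, and note that $N_1=S_t$. Given a subspace $T \subset N_1$, enlarge $U_t$ to the preimage of $T$. This lowers $\dim S_t$ by $\dim T$, raises $\dim S_{t+1}$ by the dimension of $BT \subset N_2$, and leaves the other cuts unchanged. Minimality therefore gives $\dim BT \geq C \dim T$. By Lemma~\ref{lemma: two layers} we have $\dim N_1 \geq C \dim N_0$.

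Now return to the original cutset and replace $U_{t-1}$ by $U'$. Then $S_t$ becomes zero, and $\dim S_{t-1}$ grows by at most $\dim N_0$. The weight changes by at most
$$C^{-(t-1)} \dim N_0 - C^{-t} \dim N_1 \leq 0,$$
so the new cutset is again minimal. $\blacksquare$

\begin{corol}\label{corol: bottom layer} Suppose that $D_h>0$ and $C=D_h^{1/h}$. Then every cutset has weight at least $\dim V_0$.
\end{corol}

\textbf{Proof:} For the minimal cutset of Lemma~\ref{lemma: outer layers} we have $BU_{i-1} \subset U_i$ whenever $1 \leq i \leq h-1$. Hence $S_h = BU_{h-1} \supset B^hU_0$, and
$$w \geq \dim V_0 - \dim U_0 + D_h^{-1} \dim B^hU_0 \geq \dim V_0. \qquad \blacksquare$$

\begin{thm}[Pl\"unnecke inequality for layered modules]\label{thm: Plunnecke modules} In an $h$-layered module with $V_0 \neq 0$, we have $D_j^{1/j} \geq D_h^{1/h}$ for $1 \leq j \leq h$.
\end{thm}

\textbf{Proof:} We may assume that $D_h>0$, and we put $C=D_h^{1/h}$. Given a subspace $Z \subset V_0$, define a cutset by $U_i=B^iZ$ for $i<j$ and $U_i=0$ for $i \geq j$. Its weight is $\dim V_0 - \dim Z + C^{-j} \dim B^jZ$. By Corollary~\ref{corol: bottom layer} we get $\dim B^jZ \geq C^j \dim Z$. $\blacksquare$

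\section{Correspondence principle for tensor products}
\label{section: Correspondence}

Let $G$ be a compact group. For a character $\chi$, let $M(\chi)$ be the space of functions on $G$ spanned by the matrix coefficients of a representation affording $\chi$. Functions are multiplied pointwise, and the product of two subspaces is the span of the products of their elements. The group $G \times G$ acts on functions by left and right translation, and this action respects multiplication.

\begin{prop}[Correspondence principle]\label{prop: correspondence} Let $\chi$ and $\psi$ be characters of $G$.
\begin{enumerate}
\item[(i)] We have $\dim M(\chi) = |\chi|$ and $M(\chi)M(\psi)=M(\chi\psi)$.
\item[(ii)] The non-zero $(G \times G)$-invariant subspaces of $M(\chi)$ are exactly the spaces $M(\chi')$ with $\Irr(\chi') \subset \Irr(\chi)$.
\item[(iii)] We have $\max(|\chi|,|\psi|) \leq |\chi\psi| \leq |\chi||\psi|$.
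\end{enumerate}
\end{prop}

\textbf{Proof:} By Schur orthogonality, $M(\chi)$ is the direct sum of the spaces $M(\theta)$ with $\theta \in \Irr(\chi)$. These are pairwise non-isomorphic irreducible $(G \times G)$-modules of dimension $\theta(1)^2$. The matrix coefficients of a tensor product are spanned by the products of the matrix coefficients of its factors. This proves (i), (ii) and the upper bound in (iii).

For the lower bound, choose a finite set $F \subset G$ such that restriction to $F$ is injective on $M(\psi)$. Evaluation at a point is a non-zero functional on $M(\chi)$, so some $\phi \in M(\chi)$ vanishes nowhere on $F$. Multiplication by $\phi$ embeds $M(\psi)$ in $M(\chi\psi)$. Hence $|\chi\psi| \geq |\psi|$, and by symmetry $|\chi\psi| \geq |\chi|$. $\blacksquare$

\medskip

For finite groups, the lower bound in (iii) is due to Sellke \cite{SellkeCover} and the upper bound is in \cite{LST}.

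\medskip

\textbf{Proof of Theorem~\ref{thm: Plunnecke characters}:} Put $B=M(\beta)$ and $V_i=M(\alpha\beta^i)$ for $0 \leq i \leq k$. This is a $k$-layered module on which $G \times G$ acts. Lemma~\ref{lemma: invariant} and Proposition~\ref{prop: correspondence} show that $D_i = c(\beta^i,\alpha)$ for $1 \leq i \leq k$. So the first inequality is Theorem~\ref{thm: Plunnecke modules}. If $\Irr(\alpha') \subset \Irr(\alpha)$ then $|\alpha'| \leq |\alpha|$, and $|\alpha'\beta^k| \geq |\beta^k|$ by (iii). Therefore
$$\frac{|\alpha\beta^j|}{|\alpha|} \geq c(\beta^j,\alpha) \geq c(\beta^k,\alpha)^{j/k} \geq \left( \frac{|\beta^k|}{|\alpha|} \right)^{j/k}. \qquad \blacksquare$$

\section{Full tensor powers}
\label{section: Full powers}

From now on $G$ is finite. As in \cite{SellkeCover, SellkeTQR}, we weight the constituents of $\chi$ by their degrees. Put
$$f_\chi = \frac{1}{|\chi|} \sum_{\theta \in \Irr(\chi)} \theta(1)\theta \qquad \text{and} \qquad \Delta(\chi) = \frac{|G|}{|\chi|}.$$
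Then $f_\chi(1)=1$, and orthogonality gives $\sum_{g \in G} |f_\chi(g)|^2 = \Delta(\chi)$. As $f_\chi$ is a class function, it follows that $|f_\chi(g)|^2 \leq \Delta(\chi)/|g^G|$. Consequently, if every element of a set $E \subset G$ has at least $L$ conjugates, then for $m \geq 2$ we have
\begin{equation}\label{eq: large classes}
\sum_{g \in E} |f_\chi(g)|^m \leq \Delta(\chi)^{m/2} L^{1-m/2}.
\end{equation}

\begin{lemma}\label{lemma: criterion} If $\sum_{g \neq 1} |f_{\chi_i}(g)|^m < 1$ for $i=1,\ldots,m$, then $\chi_1 \cdots \chi_m$ is full.
\end{lemma}

\textbf{Proof:} The function $f = f_{\chi_1} \cdots f_{\chi_m}$ is a linear combination of constituents of $\chi_1 \cdots \chi_m$. By H\"older's inequality, $\sum_{g \neq 1} |f(g)| < 1$. So every $\psi \in \Irr(G)$ satisfies
$$|\langle f,\psi \rangle| \geq \frac{\psi(1)}{|G|} \Big( 1 - \sum_{g \neq 1} |f(g)| \Big) > 0. \qquad \blacksquare$$

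We quote three published results. In each, the constant is absolute.
\begin{enumerate}
\item[(a)] If $G$ is simple of Lie type and its characters $\chi_1,\ldots,\chi_k$ satisfy $\prod_i |\chi_i| \geq |G|^{C_1}$, then $\chi_1 \cdots \chi_k$ is full \cite[Theorem 7]{LST}.
\item[(b)] If $n \geq 5$ and $\theta$ is a non-trivial irreducible character of $A_n$, then every irreducible character of $A_n$ occurs in $\theta^j$ for some $0 \leq j \leq C_2 \log|A_n|/\log\theta(1)$. This is the bound on diameters of McKay graphs in \cite{McKay}.
\item[(c)] We have $\sum_{\theta \in \Irr(A_n)} \theta(1)^{-1} \leq C_3$ for all $n \geq 5$ \cite{LS}.
\end{enumerate}

\textbf{Proof of Proposition~\ref{prop: full powers}:} By Proposition~\ref{prop: correspondence}(iii), the product of a full character with any character is full. So it is enough to find one full power with exponent $O(\log|G|/\log|\beta|)$. For groups of Lie type this is (a).

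Let $\theta$ be a constituent of $\beta$ of largest degree $d$. Then $\theta$ is non-trivial and $d \geq 2$. Since $G$ is simple, $|\theta(g)|<d$ for $g \neq 1$, and so $\theta^m$ is full for large $m$ by Lemma~\ref{lemma: criterion}. This disposes of any finite list of groups. By the classification we may now assume that $G=A_n$ with $n$ large.

By (c) there are at most $C_3d$ irreducible characters of degree at most $d$. Hence $|\beta| \leq C_3d^3$, and $\log|\beta| = O(\log d)$. Put $D = \lfloor C_2 \log|G|/\log d \rfloor$. By (b) and Proposition~\ref{prop: correspondence}(iii),
$$|G| \leq \sum_{j=0}^D |\theta^j| \leq (D+1)|\theta^D|.$$
Thus $\chi=\theta^D$ has $\Delta(\chi) \leq D+1 = O(n \log n)$.

Every $g \neq 1$ has at least $\binom{n}{3}$ conjugates. Indeed, $g$ moves at least $3$ points. If it moves at most $n-3$, the claim follows because $A_n$ is transitive on subsets of any given size. Otherwise $g$ has at most $n/2+1$ cycles, so its centraliser has order at most $n^{n/2+1}$, and the claim holds for large $n$.

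Now (\ref{eq: large classes}) gives $\sum_{g \neq 1} |f_\chi(g)|^4 = O(\log^2 n / n) < 1$. By Lemma~\ref{lemma: criterion}, $\theta^{4D}$ is full, and hence so is $\beta^{4D}$. $\blacksquare$

\section{Small characters}
\label{section: Small}

We use \cite[Theorem 3]{LST} in the following form, the dependence on $\eta$ being the one obtained at the end of its proof there. There is an absolute constant $C_4$ such that, for $G$ simple of Lie type and $\eta>0$,
\begin{equation}\label{eq: LST small}
|\chi| \leq |G|^{\eta} \quad \Longrightarrow \quad |\chi^2| \geq |\chi|^{2(1-C_4\sqrt{\eta})}.
\end{equation}
Pl\"unnecke's inequality lets us pass from this statement about equal factors to one about unequal factors.

\medskip

\textbf{Proof of Theorem~\ref{thm: small}:} Take logarithms to the base $|G|$, and put $b = \log|\beta|$. We may assume that $b>0$. Let $x_j = 2^{-j} \log|\beta^{2^j}|$. Then $x_0=b$, and $x_j \leq b$ by Proposition~\ref{prop: correspondence}(iii). Applying (\ref{eq: LST small}) with $\eta = 2^jb$ gives $x_{j+1} \geq x_j - C_4b\sqrt{2^jb}$. Summing a geometric series, we get
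$$x_J \geq b\left(1-3C_4\sqrt{2^Jb}\right) \qquad \text{for all } J \geq 0.$$
As $b \leq \delta \leq \delta^{2/3}$, we may choose $k=2^J$ with $\delta^{2/3} \leq kb \leq 2\delta^{2/3}$. Theorem~\ref{thm: Plunnecke characters} then yields
$$\log \frac{|\alpha\beta|}{|\alpha|} \geq \frac{\log|\beta^k| - \log|\alpha|}{k} \geq x_J - \frac{\delta}{k} \geq b\left(1-(5C_4+1)\delta^{1/3}\right). \qquad \blacksquare$$

\begin{remark} Theorem~\ref{thm: small} is false for alternating groups. Let $\pi$ be the natural permutation character of $A_n$, so that $|\pi|=(n-1)^2+1$. The constituents of $\pi^l$ come from partitions with first row of length at least $n-l$, whence $|\pi^l| \leq \sum_{i \leq l} \binom{n}{i}^2 i! \leq 4^n \, l!$. Fix $0<\delta \leq 1$ and take $l=\lfloor \delta n/2 \rfloor$ with $n$ large. Then $|\pi^l| \leq |A_n|^{\delta}$, and some $j<l$ has
$$|\pi^{j+1}|/|\pi^j| \leq (4^n \, l!)^{1/l} = O_\delta(|\pi|^{1/2}).$$
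\end{remark}

\section{Three factors}
\label{section: Three factors}

By Lemma~\ref{lemma: criterion}, Theorem~\ref{thm: cube} is a consequence of the following estimate.

\begin{prop}\label{prop: third moment} If $G$ is a finite simple group of Lie type and $\Delta(\chi) \leq |G|^{10^{-4}}$, then $\sum_{g \neq 1} |f_\chi(g)|^3 < 1$.
\end{prop}

The work lies in classical groups of large dimension. Until further notice, $\tG$ is one of $SL_n(q)$, $SU_n(q)$, $Sp_n(q)$, $\Omega_n^{\pm}(q)$, or $\Omega_n(q)$ with $nq$ odd, and $n \geq 20$. It acts on $V=\F^n$, where $\F=\F_{q^2}$ in the unitary case and $\F=\F_q$ otherwise. Let $Z$ be the group of scalars in $\tG$ and put $G=\tG/Z$. Note that $|G| \leq |\F|^{n^2}$.

We call $SL_n(q)$ the \textit{linear case} and the others the \textit{form case}. In the form case $V$ carries a non-degenerate hermitian, alternating or symmetric form $(\cdot,\cdot)$, which for orthogonal groups is the polarisation of a quadratic form. We write $N(v)$ for the value of the quadratic form in the orthogonal case, and for $(v,v)$ otherwise. Set
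$$d = \begin{cases} 2 & \text{in the linear case,} \\ 1 & \text{in the form case,} \end{cases} \qquad \qquad Q=|\F|^d.$$
The \textit{support} of $g \in \tG$ is $\nu(g) = \min_{\lambda \in \F} \operatorname{rank}(g-\lambda)$. It depends only on the image of $g$ in $G$, and it vanishes only when that image is trivial.

\begin{lemma}\label{lemma: orbits} Let $1 \leq t \leq n/4$. The $\tG$-orbit of a linearly independent $t$-tuple in $V$ has at least $|\F|^{t(n-4t)}$ elements.
\end{lemma}

\textbf{Proof:} In the linear case the orbit consists of all independent $t$-tuples, and there are at least $|\F|^{t(n-1)}$ of them.

In the form case, let $(v_1,\ldots,v_t)$ be the tuple. By Witt's theorem, its orbit under the full isometry group consists of the independent tuples $(u_1,\ldots,u_t)$ with $(u_i,u_l)=(v_i,v_l)$ and $N(u_i)=N(v_i)$ for all $i,l$. Suppose that $u_1,\ldots,u_{i-1}$ have been chosen, and let $U$ be their span. The vectors having the required products with them form a coset $u_0+U^{\perp}$. The space $(U+\F u_0)^{\perp}$ has a non-degenerate subspace of dimension at least $n-2i \geq 3$. It therefore contains vectors $a,a'$ with $N(a)=N(a')=0$ and $(a,a')=1$.

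For $y \in U^{\perp} \cap \langle a,a' \rangle^{\perp}$ and $\mu \in \F$, consider $u = u_0+y+a+\mu a'$. We have $N(u)=N(u_0+y)+N(a+\mu a')$, and $N(a+\mu a')$ takes every value of $N$ as $\mu$ varies. So for each $y$ some $\mu$ gives $N(u)=N(v_i)$. Also $u \notin U$, because $(u,a')=1$ while $U \perp a'$. This gives at least $|\F|^{n-i-1}$ choices for $u_i$.

Finally, $\tG$ has index at most $|\F|^2$ in the isometry group. Hence its orbit has at least $|\F|^{t(n-t-1)-2} \geq |\F|^{t(n-4t)}$ elements. $\blacksquare$

\begin{lemma}\label{lemma: large support} If $g \in G$ and $\nu(g)>n/200$, then $|g^G| \geq |\F|^{n^2/1000}$.
\end{lemma}

\textbf{Proof:} Lift $g$ to $\tG$ and put $t=\lceil n/800 \rceil$, so that $\nu(g)>4(t-1)$. We first choose $v_1,\ldots,v_t$ such that $v_1,gv_1,\ldots,v_t,gv_t$ are independent. Suppose that the first $i-1$ pairs span $U$ and that no $v_i$ can be found. Let $Y$ be a complement of $U$. Then $gv \in \F v+U$ for all $v \in Y$. The endomorphism of $Y$ induced by $g$ modulo $U$ thus has every non-zero vector as an eigenvector, and so it is a scalar $\lambda$. Then $(g-\lambda)V \subset U+(g-\lambda)U$, which gives the contradiction $\nu(g) \leq 4(i-1)$.

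Let $h$ be uniformly distributed in $\tG$. If its image in $G$ centralises that of $g$, then $hg=zgh$ for some $z \in Z$. In this event the tuple $(hv_i,hgv_i)_{i \leq t}$ is determined by $z$ and the vectors $hv_i$, so it takes one of at most $|\F|^{nt+1}$ values. By Lemma~\ref{lemma: orbits}, the tuple is uniformly distributed on a set of size at least $|\F|^{2t(n-8t)}$. Hence
$$|g^G| \geq |\F|^{t(n-16t)-1}.$$
If $20 \leq n \leq 800$, the exponent is $n-17 \geq n^2/1000$. If $n>800$ then $t \leq n/400$, and the exponent is at least $0.0012n^2-1 \geq n^2/1000$. $\blacksquare$

\medskip

We turn to elements of small support. Suppose that $\nu(g)=s$ with $1 \leq s \leq n/4$, and write a lift of $g$ as $\lambda x$ with $\operatorname{rank}(x-1)=s$. In the form case, the $\lambda$-eigenspace of the lift has dimension greater than $n/2$, so the form does not vanish on it. It follows that the scalar $\lambda$ is an isometry, and hence so is $x$. In particular $\ker(x-1)=\im(x-1)^{\perp}$. Define
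$$[x] = \begin{cases} \im(x-1) \oplus \im(x^*-1) \subset V \oplus V^* & \text{in the linear case,} \\ \im(x-1) \subset V & \text{in the form case,} \end{cases}$$
where $x^*$ is the transpose of $x$. Then $\dim [x]=ds$, $[x^{-1}]=[x]$, and $[hxh^{-1}]=h[x]$ for $h \in \tG$.

\begin{lemma}\label{lemma: count} For $1 \leq s \leq n/4$, at most $Q^{sn+s^2}$ elements of $G$ have support $s$.
\end{lemma}

\textbf{Proof:} The element $g$ is determined by $x$. In the linear case there are at most $q^{2sn}$ matrices of rank $s$. In the form case there are at most $|\F|^{sn}$ choices for $W=\im(x-1)$, and then $x-1$ is given by a linear map $V/W^{\perp} \to W$. $\blacksquare$

\medskip

The next lemma is a case of Scott's inequality \cite{Scott}. We include the short proof.

\begin{lemma}[Scott]\label{lemma: Scott} Let $x_1,\ldots,x_l \in GL(V)$, assumed to be isometries in the form case. If $x_1 \cdots x_l=1$, then $\dim \sum_i [x_i] \leq \frac{1}{2} \sum_i \dim [x_i]$.
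\end{lemma}

\textbf{Proof:} Put $W_i=\im(x_i-1)$, and consider the maps $V \to \bigoplus_i W_i \to V$ given by
$$v \mapsto ((x_i-1)v)_i \qquad \text{and} \qquad (w_i)_i \mapsto \sum_i x_1 \cdots x_{i-1}w_i.$$
Their composite is $x_1 \cdots x_l-1=0$. The first has kernel $\bigcap_i \ker(x_i-1)$. The second has image $\sum_i W_i$, since $x_1 \cdots x_{i-1}w \equiv w$ modulo $W_1+\cdots+W_{i-1}$. Therefore
$$\operatorname{codim} \bigcap_i \ker(x_i-1) + \dim \sum_i W_i \leq \sum_i \dim W_i.$$
The first term equals $\dim \sum_i \im(x_i^*-1)$ in general, and $\dim \sum_i W_i$ in the form case. The result follows in both cases. $\blacksquare$

\begin{lemma}\label{lemma: return} Let $g \in G$ have support $s \geq 1$, and let $k \geq 1$ be such that $m=ks \leq n/4$. If $g_1,\ldots,g_{2k}$ are independent uniformly random conjugates of $g$, then
$$\mathbb{P}\left( g_1 \cdots g_k \, g_{k+1}^{-1} \cdots g_{2k}^{-1} = 1 \right) \leq Q^{-m(n-12m)}.$$
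\end{lemma}

\textbf{Proof:} Let $x$ be as above and put $x_i=h_ixh_i^{-1}$, where the $h_i$ are independent and uniform in $\tG$. The event in question says that $x_1 \cdots x_k x_{k+1}^{-1} \cdots x_{2k}^{-1}$ is a scalar. This product fixes a subspace of codimension at most $2m<n$, so the scalar is $1$. By Lemma~\ref{lemma: Scott}, the event implies that
\begin{equation}\label{eq: small span}
\dim \sum_{i=1}^{2k} h_i[x] \leq dm.
\end{equation}

Fix an ordered basis $\mathbf{w}$ of $[x]$. In the linear case we take it to consist of $s$ vectors of $V$ and $s$ vectors of $V^*$. We claim that the $\tG$-orbit of $\mathbf{w}$ has at least $Q^{s(n-4s)}$ elements. In the form case this is Lemma~\ref{lemma: orbits}. In the linear case, if $h$ fixes $\mathbf{w}$ then $h-1$ vanishes on a given subspace of dimension $s$ and takes values in a given subspace of codimension $s$. So the stabiliser has order at most $q^{(n-s)^2}$. As $|SL_n(q)| \geq q^{n^2-2}$, the claim follows.

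List the $2dm$ vectors of $h_1\mathbf{w},\ldots,h_{2k}\mathbf{w}$ in order. If (\ref{eq: small span}) holds, then at least $dm$ of them lie in the span of their predecessors. Fix a set $J$ of $dm$ positions in the list, of which $j_i$ belong to the $i$-th block. There are at most $2^{2dm} \leq Q^{2m}$ choices of $J$.

Condition on $h_1,\ldots,h_{i-1}$. A vector of $V$ that lies in the span of its predecessors lies in the span of those that belong to $V$, and there are fewer than $2m$ of these. The same holds for $V^*$. Hence at most $|\F|^{n(ds-j_i)+2mj_i}$ values of $h_i\mathbf{w}$ make all the $j_i$ chosen vectors depend on their predecessors. By the claim, the conditional probability of this is at most
$$|\F|^{-j_i(n-2m)} Q^{4s^2}.$$
We multiply over the $2k$ blocks, use $\sum_i j_i=dm$, and sum over $J$. The probability of (\ref{eq: small span}) is thus at most
$$Q^{2m-m(n-2m)+8ks^2} \leq Q^{-m(n-12m)}. \qquad \blacksquare$$

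\begin{lemma}\label{lemma: small support} Suppose that $\Delta(\chi) \leq |G|^{10^{-4}}$ and that $g \in G$ has support $s$ with $1 \leq s \leq n/200$. Then $|f_\chi(g)| \leq Q^{-0.43sn}$.
\end{lemma}

\textbf{Proof:} Choose $k$ so that $m=ks$ lies between $n/200$ and $n/100$. By the Frobenius formula, the probability in Lemma~\ref{lemma: return} equals
$$\frac{1}{|G|} \sum_{\theta \in \Irr(G)} \theta(1)^2 \left| \frac{\theta(g)}{\theta(1)} \right|^{2k}.$$
Now $f_\chi(g)$ is the average of $\theta(g)/\theta(1)$ over $\theta \in \Irr(\chi)$, with weights $\theta(1)^2/|\chi|$. Jensen's inequality and Lemma~\ref{lemma: return} give
$$|f_\chi(g)|^{2k} \leq \Delta(\chi) \, Q^{-m(n-12m)} \leq Q^{-m(n-12m-10^{-4}n^2/m)} \leq Q^{-0.86mn},$$
since $12m \leq 0.12n$ and $10^{-4}n^2/m \leq 0.02n$. It remains to take $2k$-th roots. $\blacksquare$

\medskip

\textbf{Proof of Proposition~\ref{prop: third moment}:} Suppose first that $G$ is classical with $n \geq 20$. We have $\Delta(\chi) \leq |\F|^{10^{-4}n^2}$, so Lemma~\ref{lemma: large support} and (\ref{eq: large classes}) give
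$$\sum_{\nu(g)>n/200} |f_\chi(g)|^3 \leq |\F|^{\left(\frac{3}{2} \cdot 10^{-4} - \frac{1}{2000}\right)n^2} \leq |\F|^{-n^2/3000} < 1.$$
If $n<200$, this accounts for every $g \neq 1$. If $n \geq 200$, the sum above is at most $2^{-13}$, while Lemmas~\ref{lemma: count} and~\ref{lemma: small support} give
$$\sum_{1 \leq \nu(g) \leq n/200} |f_\chi(g)|^3 \leq \sum_{1 \leq s \leq n/200} Q^{sn+s^2-1.29sn} \leq \sum_{s \geq 1} Q^{-sn/4} \leq 2^{-49}.$$
The total is again less than $1$.

The remaining groups are the exceptional groups and the classical groups of dimension at most $19$. Such a group over $\F_q$ has order at most $q^{361}$. By the bounds of Landazuri and Seitz \cite{LaSe}, its non-trivial irreducible characters have degree at least $(q-1)/2$. Applying this to the permutation character of $G$ on a non-trivial conjugacy class, we see that the class has at least $(q+1)/2 \geq q^{1/2} \geq |G|^{1/1000}$ elements. By (\ref{eq: large classes}),
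$$\sum_{g \neq 1} |f_\chi(g)|^3 \leq |G|^{\frac{3}{2} \cdot 10^{-4} - \frac{1}{2000}} < 1. \qquad \blacksquare$$

\end{document}
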